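# Nef divisors modulo p and varieties of globally F-regular type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nef divisors on a projective variety of globally F-regular type have no higher cohomology, as conjectured by Cascini, Kawakami and Takagi. We also prove the Schwede–Smith conjecture for varieties with nef anticanonical divisor, in every dimension. Both results follow from a cone theorem for the reductions modulo $p$ of limits of log canonical divisors.

## 1. Introduction

Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic zero. Spread out $X$, and the finitely many divisors under discussion, over a finitely generated subring $A$. Write $X_\mu$ for the geometric fibre over a closed point $\mu\in\operatorname{Spec}A$. "For general $\mu$" means for all closed points of a dense open set.

The variety $X$ is of *globally F-regular type* if $X_\mu$ is globally F-regular for general $\mu$. It is of *dense globally F-regular type*, or of *dense F-split type*, if $X_\mu$ is globally F-regular, or globally F-split, for a Zariski dense set of $\mu$. Each of these three conditions implies the next. The same terms apply to pairs [SS].

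### Previous results

Nefness does not in general survive reduction modulo $p$ [La]. It does survive if the stable base locus has dimension at most one [Ke, CKT]. This failure is the main obstacle in two open problems.

1. **Vanishing.** Nef divisors on a variety of globally F-regular type should have no higher cohomology. For Cartier divisors this was stated without proof by Smith [Sm]. Cascini, Kawakami and Takagi found a gap in a later argument of Schoutens and posed the statement as [CKT, Conjecture 3.3]. They proved it when the stable base locus has dimension at most one.

2. **The Schwede–Smith conjecture** [SS, Question 7.1]. Varieties of globally F-regular type should be of Fano type. This is known for surfaces (Gongyo–Takagi, Hwang–Park, Okawa; see [CKT]) and for Mori dream spaces [GOST]. When $-K_X$ is nef, it is known for smooth threefolds, and when the stable base locus of $-K_X$ has dimension at most one [CKT]. Ajit and Apsley [AA] obtain Fano type under the additional hypothesis of a uniform lower bound on F-signatures.

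### New results

We settle the first problem completely, and the nef case of the second.

**Theorem A.** *If $X$ is of dense globally F-regular type and $N$ is a nef $\mathbb Q$-Cartier Weil divisor, then $H^j(X,\mathcal O_X(N))=0$ for all $j>0$.*

**Theorem B.** *Let $(X,\Delta)$ be a pair of dense globally F-regular type with $-(K_X+\Delta)$ nef. Then $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is big. In particular, $X$ is of Fano type.*

Corollary 6.1 extends Theorem B to varieties that have an anticanonical minimal model. We do not prove the Schwede–Smith conjecture without such a hypothesis.

Both theorems follow from the next one.

**Theorem C.** *Let $N$ be a nef $\mathbb Q$-Cartier divisor on $X$. Then $N_\mu$ is nef for general $\mu$ in each of the following cases:*

*(a) $aN-(K_X+\Delta)$ is nef for some lc pair $(X,\Delta)$ and some $a\in\mathbb Q$;*

*(b) $X$ is of dense F-split type.*

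Case (a) includes $N=\pm(K_X+\Delta)$. It also includes every nef $N$ when $-(K_X+\Delta)$ is nef. Such divisors need not be semiample.

Call a class $D\in N^1(X)_{\mathbb R}$ *limit adjoint* if it is a limit of classes $K_X+\Delta^m$ with $(X,\Delta^m)$ lc.

**Theorem D.** *Let $D$ be a limit adjoint $\mathbb R$-Cartier divisor. For general $\mu$, every $D_\mu$-negative extremal ray of $\overline{NE}(X_\mu)$ is spanned by a rational curve $C$ with $-D_\mu\cdot C\le 2n$.*

### Method and credit

The starting point is the key idea of Choi, Jang and Lee [CJL]. For a potentially klt triple $(X,\Delta,G)$, they approximate $K_X+\Delta+G$ by klt pairs and deduce a cone theorem with length bound $2n$. Taking $G=-(1+\varepsilon)(K_X+\Delta)$ then gives control of the $(K_X+\Delta)$-positive rays.

Theorem D carries their cone theorem to characteristic $p$. We apply it with $\varepsilon$ large, so that the length bound excludes those rays altogether.

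The difficulty is that each approximating pair has its own bad primes. We handle this by induction on dimension, passing between characteristics with ultraproducts. The other ingredients are Schwede's F-adjunction [Sc1], the construction of F-pure centres in the spirit of [CTX], approximation by test ideals as in [Mu], and the Hasse derivative technique of [AA], found independently by Luo and Polstra.

## 2. Conventions and quoted results

A *pair* $(X,\Delta)$ consists of a normal projective variety and an effective $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. A variety $X$ is *klt* if $(X,0)$ is, and then $A_X(E)$ denotes the log discrepancy of a divisor $E$ over $X$.

We write $\operatorname{Nklt}$ and $\operatorname{Nlc}$ for the unions of the centres of divisors with log discrepancy $\le0$ and $<0$. An *lc centre* is the centre of a divisor of log discrepancy $0$, provided this centre is not contained in $\operatorname{Nlc}$.

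We use the following known results.

**(Q1)** [Bi] For a nef $\mathbb R$-Cartier divisor $M$ on a projective variety, $\mathbf B_+(M)$ is the union of the positive-dimensional subvarieties on which $M$ is not big. In particular, $M$ is not big on any component of $\mathbf B_+(M)$.

**(Q2)** Bend and break [Ko, II.5.8]. Let $C$ be a projective curve in the smooth locus of a $d$-dimensional projective variety $Y$, with $K_Y\cdot C<0$. For every nef $\mathbb R$-divisor $L$ there is a rational curve $C'$ with $L\cdot C'\le 2d\,(L\cdot C)/(-K_Y\cdot C)$.

**(Q3)** [Mu, Sc2] Let $W$ be smooth and projective of dimension $n$ in characteristic $p$. Let $\tau$ be the test ideal of an effective $\mathbb Q$-divisor $\Gamma$. For every divisor $E$ over $W$ and every point $w\in W$,
$$\operatorname{ord}_E\tau\le\operatorname{ord}_E\Gamma,\qquad \operatorname{ord}_w\tau\ge\operatorname{mult}_w\Gamma-n.$$
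If $H$ is very ample, $L$ is Cartier and $L-K_W-\Gamma-(n+1)H$ is ample, then $\tau\otimes\mathcal O_W(L)$ is globally generated.

**(Q4)** General reductions of klt pairs are strongly F-regular [Ta, Corollary 3.4]. In a strongly F-regular local ring of dimension at most $n$ with infinite residue field, $\overline{\mathfrak c^{\,n}}\subset\mathfrak c$ for every ideal $\mathfrak c$. This is the Briançon–Skoda theorem of [HH], applied to a minimal reduction.

**(Q5)** Subadjunction. In characteristic zero, let $Y$ be an lc centre of a pair $(X,\Theta)$, with normalization $\bar Y$. Let $H$ be an ample $\mathbb Q$-divisor. There is a pair $(\bar Y,\Theta_Y)$ with
$$K_{\bar Y}+\Theta_Y\equiv(K_X+\Theta+H)|_{\bar Y}$$
whose non-klt locus maps into the union of $\operatorname{Nlc}(X,\Theta)$ and the lc centres properly contained in $Y$.

This is [FH, Theorem 1.1], after the nef part plus $H$ is absorbed into the boundary by Kodaira's lemma. It also uses that, off $\operatorname{Nlc}$, an intersection of lc centres is a union of lc centres [Fu, Theorem 9.1].

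**(Q6)** A normal variety $Y$ in characteristic zero has a *canonical modification*: a projective birational morphism $X'\to Y$ with $X'$ canonical and $K_{X'}$ relatively ample [BCHM]. By the negativity lemma, the crepant pullback to $X'$ of any pair on $Y$ has effective boundary. The same holds for any pair on a general reduction of $Y$.

**(Q7)** [SS, Theorem 4.3], [HW] In characteristic $p$, a globally F-regular pair $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is big. A globally F-split normal projective variety has an lc pair $(X,\Theta)$ with $K_X+\Theta\sim_{\mathbb Q}0$.

### Rays

An extremal ray $R\subset\overline{NE}(X)$ is *exposed* if $R=M^\perp\cap\overline{NE}(X)$ for a nef class $M$. A $D$-negative extremal ray is *$D$-short* if it is spanned by a rational curve $C$ with $-D\cdot C\le2\dim X$.

A closed set $Z\subset X$ *carries* $R$ if $R$ lies in the closed cone spanned by the curves in $Z$. We need two facts.

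**(R1)** If $Z\cup Z'$ carries $R$, then $Z$ or $Z'$ does. This follows from extremality.

**(R2)** Let $f:X'\to X$ be a morphism of projective varieties whose image carries $R$. Then $f_*R'=R$ for some extremal ray $R'$ of $\overline{NE}(X')$. If $Z'$ carries $R'$, then $f(Z')$ carries $R$.

Indeed, $\overline{NE}(X')$ surjects onto $\overline{NE}(f(X'))$ by [FL, Corollary 3.22]. Write a preimage of a generator of $R$ as a sum of extremal classes. Each summand maps into $R$, and at least one has nonzero image.

## 3. Extremal rays in characteristic p

Let $(\mathcal O,\mathfrak m)$ be the local ring at a point $x$, not necessarily closed, of a normal variety over an algebraically closed field of characteristic $p$. For $q=p^e$, set
$$I_q=\{f\in\mathcal O:\ \phi(f)\in\mathfrak m\text{ for all }\phi\in\operatorname{Hom}_{\mathcal O}(F^e_*\mathcal O,\mathcal O)\}.$$
This ideal contains $\mathfrak m^{[q]}$ and is preserved by every $\mathcal O^q$-linear map $\mathcal O\to\mathcal O$.

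Call an effective $\mathbb Q$-Cartier divisor $\Gamma$ *F-pure at $x$* if some Cartier multiple $r\Gamma$ has a local equation $g$ with $g^{\lfloor(q-1)/r\rfloor}\notin I_q$ for all sufficiently divisible $e$.

**Lemma 3.1.** *Let $X$ be a strongly F-regular projective variety, with $K_X$ $\mathbb Q$-Cartier of index prime to $p$. Let $D\in N^1(X)_{\mathbb R}$ and $G=D-K_X$. Let $R$ be an exposed $D$-negative ray that is not $D$-short. Then:*

1. *$G\cdot R<0$;*
2. *there is a subvariety $V$ carrying $R$ such that no effective $\mathbb Q$-Cartier divisor with class sufficiently close to $G$ is F-pure at the generic point of $V$.*

*Proof.* Let $M$ be a nef class exposing $R$. Let $V$ be a component of $\mathbf B_+(M)$, with dimension $d$, generic point $\eta$ and normalization $\bar V$. We allow $V=X$. Fix a very ample $H$ with $\mathcal I_V(H)$ globally generated.

Let $\nu$ be maximal with $M^\nu H^{d-\nu}\cdot V>0$. By (Q1), $\nu<d$. The class
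$$\gamma=M^\nu H^{d-\nu-1}\cdot V$$
is a limit of effective 1-cycles on $V$, with $H\cdot\gamma>0$ and $M\cdot\gamma=0$. So $\gamma$ spans $R$, and $V$ carries $R$. Put $\kappa=M^\nu H^{d-\nu-1}\cdot K_{\bar V}$.

**Claim 1.** *If $\Gamma$ is F-pure at $\eta$, then $\kappa\le(K_X+\Gamma)\cdot\gamma$.*

Subtracting a small ample class from $M$ and taking a multiple gives a Cartier divisor $P$ with $\operatorname{Bs}|P|=\mathbf B_+(M)$ and $P\cdot\gamma<0$. In $\mathcal O=\mathcal O_{X,\eta}$, the base ideal $\mathfrak b$ of $|P|$ satisfies $\mathfrak m^\lambda\subset\mathfrak b\subset\mathfrak m$ for some $\lambda\geq 1$.

Take $e$ sufficiently divisible, so that $(q-1)K_X$ is Cartier and $f_0=g^{\lfloor(q-1)/r\rfloor}\notin I_q$. Let $j$ be maximal with $f_0\mathfrak b^j\not\subset I_q$. Multiplying $f_0$ by $j$ suitable sections of $P$ gives $f_1\notin I_q$ with $f_1\mathfrak b\subset I_q$.

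Next let $l$ be maximal with $f_1\mathfrak m^l\not\subset I_q$. Then $l<\lambda$. Multiplying $f_1$ by $l$ suitable sections of $\mathcal I_V(H)$ gives $f$ with
$$f\notin I_q,\qquad f\mathfrak m\subset I_q.\tag{3.1}$$
Here $f$ is the local equation of an effective Cartier divisor
$$E\sim\lfloor(q-1)/r\rfloor\, r\Gamma+jP+lH.$$

The trace $F^e_*\mathcal O_X((1-q)K_X)\to\mathcal O_X$ generates $\operatorname{Hom}(F^e_*\mathcal O,\mathcal O)$ as an $F^e_*\mathcal O$-module. Restrict it to $F^e_*\mathcal L$, where $\mathcal L=\mathcal O_X((1-q)K_X-E)$. By (3.1), it induces a nonzero map
$$\phi:F^e_*(\mathcal L|_V)\to\mathcal O_V.$$

This map extends to $\bar V$. To see this, work locally and let $\mathfrak c$ be the conductor. For $c\in\mathfrak c$ and $u\in\mathcal O_{\bar V}$, the identity $u\phi(c)=\phi(u^qc)$ gives $\phi(\mathfrak c)\subset\mathfrak c$. Then $c\phi(u)=\phi(c^qu)\in\mathfrak c$, so $\phi(u)$ is integral.

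By duality, $(q-1)(K_X|_{\bar V}-K_{\bar V})+E|_{\bar V}$ is linearly equivalent to an effective divisor. Intersect it with $M^\nu H^{d-\nu-1}$ and use $P\cdot\gamma<0$:
$$(q-1)\kappa\le(q-1)K_X\cdot\gamma+\lfloor(q-1)/r\rfloor\, r\,\Gamma\cdot\gamma+\lambda H\cdot\gamma.$$
Letting $q\to\infty$ proves the claim.

**Claim 2.** *We have $\kappa>D\cdot\gamma$.*

Suppose $\kappa\le D\cdot\gamma<0$. Approximate $M$ by rational ample classes and take general complete intersection curves on $\bar V$. They lie in the smooth locus. Applying (Q2) with $L=kM+H$ gives, for each $k\ge1$, a rational curve $C_k\subset V$ with
$$(kM+H)\cdot C_k\le 2d\,\frac{H\cdot\gamma}{-D\cdot\gamma}+\frac1k.$$
These curves have bounded degree, so one numerical class $[C]$ occurs infinitely often. Then $M\cdot C=0$ and $H\cdot C\le2d\,(H\cdot\gamma)/(-D\cdot\gamma)$. Thus $C$ spans $R$ and $-D\cdot C\le2d$, a contradiction.

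The two claims give $\Gamma\cdot\gamma\ge\kappa-K_X\cdot\gamma>G\cdot\gamma$ for every $\Gamma$ that is F-pure at $\eta$. This proves (2). Taking $\Gamma=0$ proves (1). ∎

## 4. Passing between characteristics

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. "Almost all $i$" means all $i$ in some member of $\mathcal U$. Let $k_i=\overline{\mathbb F}_{p_i}$ with $p_i\to\infty$. The ultraproduct $\mathbb K=\prod k_i/\mathcal U$ is abstractly isomorphic to $\mathbb C$.

An object $X$ of finite type over $\mathbb K$ is defined over a finitely generated subring. That subring maps to $k_i$ for almost all $i$, which gives *reductions* $X_i$. We use the following standard facts.

**(U1)** Constructible properties hold over $\mathbb K$ if and only if they hold for almost all $i$. This applies to integrality, normality, inclusions, ampleness, multiplicity loci, and log resolutions together with their discrepancies.

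**(U2)** For $X$ projective and $L$ a line bundle, $H^0(X,L)$ is the ultraproduct of the spaces $H^0(X_i,L_i)$. Subvarieties $Y_i\subset X_i$ of bounded degree are cut out set-theoretically by forms of bounded degree. They are therefore the reductions of a subvariety $Y\subset X$.

**(U3)** Fix Cartier divisors forming a basis of $N^1(X)_{\mathbb R}$. They define linear maps $D\mapsto D_i$ to $N^1(X_i)_{\mathbb R}$. For almost all $i$, these maps are compatible with any given divisor or pullback. There is one member of $\mathcal U$ on which *every* big rational class reduces to the class of an effective $\mathbb Q$-Cartier divisor. This last statement is semicontinuity of $h^0$ on one flat model.

In the next two lemmas, $X$ is a projective klt variety of dimension $n\ge1$ over $\mathbb K$, and $\pi:W\to X$ is a projective resolution.

The first lemma is a variant of the uniform estimates in [AA]. We need it at all points simultaneously, so we include a proof.

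**Lemma 4.1.** *There is $\delta>0$ with the following property for almost all $i$. Let $x\in X_i$ be any point and $\Gamma$ an effective $\mathbb Q$-Cartier divisor on $X_i$. If $\operatorname{mult}_w\pi^*\Gamma\le\delta$ for all $w\in\pi^{-1}(x)$, then $\Gamma$ is F-pure at $x$.*

*Proof.* Using a finite affine cover, we may work over $\operatorname{Spec}S$ with $S=\mathbb K[x_1,\dots,x_s]$. Cover its preimage in $W$ by finitely many charts with étale coordinates $y=(y_1,\dots,y_n)$. Each chart gives Hasse derivatives $\partial^\alpha$ on the function field.

For each chart, let $P_l(y,T)\in\mathbb K[y,T]$ be an irreducible equation of $x_l$. Expand
$$P_l(y+t,x_l+u)=\sum P_{l,\alpha,k}\,t^\alpha u^k.$$
Then $P_{l,0,0}=0$ and $P_{l,0,1}\ne0$. Choose $0\ne b\in S$ with $bP_{l,\alpha,k}/P_{l,0,1}\in S$ for all indices and all charts. These relations persist for almost all $i$.

After division by $bP_{l,0,1}$, the equation $P_l(y+b^2t,x_l+bu)=0$ becomes
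$$u+Q(t,u)=0,\qquad Q\in(t,u^2)S_i[t,u].$$
It has a solution $u\in(t)S_i[[t]]$. By uniqueness in Hensel's lemma,
$$x_l+bu=\sum_\alpha b^{2|\alpha|}\partial^\alpha(x_l)\,t^\alpha.$$
Taylor expansion is a ring homomorphism. Hence $b^{2|\alpha|}\partial^\alpha$ preserves $S_i$ and its local ring $\mathcal O$ at $x$. For $|\alpha|<q$ this operator is $\mathcal O^q$-linear, so it preserves $I_q$.

Choose a rational $\epsilon\in(0,1)$ with $(\operatorname{Spec}S,\epsilon\operatorname{div}b)$ klt. By (Q4), almost all its reductions are strongly F-regular. Hence $b^{\lfloor\epsilon(q-1)\rfloor}\notin I_q$ for sufficiently divisible $e$. Set $\delta=\epsilon/2n$.

Let $g$ be a local equation of a Cartier multiple $r\Gamma$. Put $h=g^{\lfloor(q-1)/r\rfloor}$ and $m=\lfloor\delta(q-1)\rfloor$. Let $\mathfrak c\subset\mathcal O$ be generated by the elements $b^{2m}\partial^\alpha h$, for $|\alpha|\le m$ and all charts.

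At each $w$ over $x$, the function $h$ has multiplicity at most $m$, so one of these $\partial^\alpha h$ is a unit. Thus $b^{2m}\in\mathfrak c\,\mathcal O_{W_i,w}$ for all such $w$. Since $\pi$ is proper, $b^{2m}\in\bar{\mathfrak c}$. By (Q4), $b^{2mn}\in\mathfrak c$.

If $h\in I_q$, then $\mathfrak c\subset I_q$, so $b^{2mn}\in I_q$. This is impossible because $2mn\le\epsilon(q-1)$. ∎

Say that divisors $\Gamma_i$ on $X_i$ *converge to* $G\in N^1(X)_{\mathbb R}$ if $\Gamma_i\equiv(G^{(i)})_i$ for classes $G^{(i)}\in N^1(X)_{\mathbb R}$ with $\lim_{\mathcal U}G^{(i)}=G$.

**Lemma 4.2.** *Let effective $\mathbb Q$-Cartier divisors $\Gamma_i$ converge to $G$. There are effective $\mathbb Q$-Cartier divisors $B^m$ on $X$, with classes tending to $G$, such that:*

*(a) for each $m$ and almost all $i$, we have $\operatorname{Nklt}(X,B^m)_i\subset\operatorname{Nlc}(X_i,\Gamma_i)$;*

*(b) for each $\delta>0$ there is an integer $c>0$ such that, for each large $m$ and almost all $i$,*
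$$\pi\big(\{w\in W_i:\operatorname{mult}_w\pi^*\Gamma_i\ge\delta\}\big)\subset\operatorname{Nklt}(X,cB^m)_i.$$

*Proof.* Fix a very ample $H_W$ on $W$. Choose a Cartier divisor $H$ on $X$ and $F\ge0$ on $W$ with
$$\pi^*H\sim K_W+(n+2)H_W+F.$$
Since $X$ is klt, there is an integer $\beta\ge1$ with $\operatorname{ord}_EF<\beta A_X(E)$ for all $E$. Choose Cartier divisors $G^m$ such that the classes $G^m-mG$ are ample and bounded.

Fix $m$. Put $L=\pi^*G^m+K_W+(n+2)H_W$, and let $\tau_i$ be the test ideal of $m\pi^*\Gamma_i$. For almost all $i$, the class $G^m-mG^{(i)}$ lies in a fixed rational polytope of ample classes, so its reduction is ample. By (Q3), $\tau_i\otimes\mathcal O(L_i)$ is globally generated.

By (U2), the spaces of sections of these sheaves define a linear subsystem of $|L|$. Its base ideal $\mathfrak t$ has reductions $\tau_i$. Let $S$ be a general member. Since $S+F\sim\pi^*(G^m+H)$, the formula
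$$\pi^*B^m=\frac{S+F}{m+\beta}$$
defines an effective $\mathbb Q$-Cartier divisor $B^m$ on $X$. The classes of the $B^m$ tend to $G$.

(a) Take a log resolution of $\mathfrak t$, $F$ and $K_{W/X}$. The moving part of $S$ is smooth and transversal there, and its coefficient is $1/(m+\beta)<1$. Hence $\operatorname{Nklt}(X,B^m)$ is the union of the centres of finitely many divisors $E$ with
$$\operatorname{ord}_E\mathfrak t+\operatorname{ord}_EF\ge(m+\beta)A_X(E).$$
For each of them and almost all $i$, (Q3) gives
$$m\operatorname{ord}_{E_i}\Gamma_i\ge\operatorname{ord}_{E_i}\tau_i=\operatorname{ord}_E\mathfrak t>mA_{X_i}(E_i).$$

(b) If $\operatorname{mult}_w\pi^*\Gamma_i\ge\delta$, then $\operatorname{mult}_wS_i\ge m\delta-n$ by (Q3). For large $m$, the point $w$ therefore lies in the reduction of
$$Z=\{z\in W:\operatorname{mult}_z\pi^*B^m\ge\delta/2\}.$$
Blowing up a closed point $z\in W$ gives a divisor with $A_X=n+\operatorname{mult}_zK_{W/X}$. This is at most a constant $c_0$. Thus $\pi(Z)\subset\operatorname{Nklt}(X,cB^m)$ whenever $c\ge2c_0/\delta$. ∎

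## 5. The cone theorem modulo p

**Lemma 5.1.** *Let $X$ be a projective klt variety in characteristic zero. Let $\Theta$ range over effective $\mathbb Q$-Cartier divisors whose classes lie in a bounded set. Then the lc centres of the pairs $(X,\Theta)$ have bounded degree.*

*Proof.* Fix a very ample $H$. Choose $d$ such that $dH-K_X-s\Theta$ is ample for all these $\Theta$ and all $s\in[0,1]$.

Given an lc centre $Y$, choose $a$ with $\mathcal I_Y(aH)$ globally generated, and take $0<\epsilon\ll1/a$. The pair $(X,(1-\epsilon)\Theta)$ is klt near the generic point of $Y$. Adding $\mathcal I_Y^{1/a}$ makes it non-klt along $Y$. So $Y$ is a component of the zero set of the multiplier ideal
$$\mathcal J=\mathcal J\big((X,(1-\epsilon)\Theta);\mathcal I_Y^{1/a}\big).$$
By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal J((d+n+1)H)$ is globally generated. Bézout's theorem bounds $\deg Y$. ∎

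Let $X$ be projective over $\mathbb K$, and let $R_i\subset\overline{NE}(X_i)$ be extremal rays. Call a closed set $Z\subset X$ *thin* if $Z_i$ does not carry $R_i$ for almost all $i$. Closed subsets of thin sets are thin. By (R1), so are finite unions of thin sets.

**Proposition 5.2.** *Let $X$ be a projective klt variety over $\mathbb K$. Let $D\in N^1(X)_{\mathbb R}$, and let $R_i$ be $D_i$-negative extremal rays. Suppose $D=\lim_m(K_X+\Delta^m)$ for pairs $(X,\Delta^m)$ whose non-klt loci are thin. Then $R_i$ is $D_i$-short for almost all $i$.*

*Proof.* We use induction on $n=\dim X$; the case $n=0$ is vacuous. Suppose that $R_i$ is not $D_i$-short for almost all $i$.

**Step 1: we may assume that the rays are exposed.**

Fix $i$. Near $R_i$, the function $-D_i$ is bounded below by a positive multiple of an ample class. The short rays near $R_i$ are therefore spanned by curves of bounded degree, and there are finitely many of them. So every extremal ray close enough to $R_i$ is $D_i$-negative and not short.

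Not being carried by a given closed set is also an open condition. Consider those $m\le i$ for which $\operatorname{Nklt}(X,\Delta^m)_i$ is defined and does not carry $R_i$. By Straszewicz's theorem, exposed rays are dense among extremal rays. We can therefore replace $R_i$ by an exposed ray that is $D_i$-negative, not short, and not carried by any of these finitely many sets. The hypotheses still hold for the new sequence of rays.

**Step 2: singular divisors in characteristic zero.**

Put $G=D-K_X$. It is pseudoeffective, being the limit of the $\Delta^m$. By (Q4), Lemma 3.1 applies to almost all $X_i$. It gives subvarieties $V_i$ carrying $R_i$, and the inequality
$$G_i\cdot R_i<0.\tag{5.1}$$

Choose big rational classes $G^{(i)}\to G$, with each $(G^{(i)})_i$ as close to $G_i$ as Lemma 3.1(2) requires. By (U3), $(G^{(i)})_i$ is the class of an effective $\mathbb Q$-Cartier divisor $\Gamma_i$. This divisor is not F-pure at the generic point of $V_i$.

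By Lemma 4.1, $\pi^*\Gamma_i$ has multiplicity greater than $\delta$ at some point over that generic point. Lemma 4.2(b) now gives effective divisors $B^m\to G$ and a constant $c$ such that $\operatorname{Nklt}(X,cB^m)$ is not thin for large $m$. We discard the other values of $m$.

**Step 3: lc centres carrying the rays.**

The set $\operatorname{Nklt}(X,\Delta^m+sB^m)$ is thin for $s=0$ and not thin for $s=c$. Computing on a log resolution shows that there is a least $s_m\in(0,c]$ for which it is not thin, and that $s_m$ is rational. Put $\Theta^m=\Delta^m+s_mB^m$.

The set $\operatorname{Nlc}(X,\Theta^m)$ lies in the non-klt locus for a slightly smaller $s$, so it is thin. Hence some lc centre of $(X,\Theta^m)$ is not thin. Choose a minimal such centre $Y^m\subsetneq X$. Let $\Sigma^m$ be the union of $\operatorname{Nlc}(X,\Theta^m)$ and the lc centres properly contained in $Y^m$. Then $\Sigma^m$ is thin.

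Fix an ample $H$ and put $D^m=K_X+\Theta^m+H/m$. By (Q5), the normalization of $Y^m$ has a pair whose log canonical divisor is numerically the pullback of $D^m$, and whose non-klt locus maps into $\Sigma^m$.

By Lemma 5.1, the $Y^m$ have bounded degree. After passing to a subsequence, $s_m\to s\ge0$. Then $D^m\to D':=D+sG$, and (5.1) gives
$$D'_i\le D_i<0\quad\text{on }R_i\setminus\{0\}.\tag{5.2}$$

**Step 4: replacing the $Y^m$ by one subvariety.**

For each $m$, the following hold for almost all $i$:

- $Y^m_i$ is a proper subvariety of $X_i$, has the same degree as $Y^m$, and carries $R_i$.
- $\Sigma^m_i$ does not carry $R_i$.
- The normalization of $Y^m_i$ has a pair whose log canonical divisor is numerically the pullback of $D^m_i$, and whose non-klt locus maps into $\Sigma^m_i$.

Let $m(i)$ be the largest $m\le i$ for which all three hold. Then $m(i)\to\infty$ along $\mathcal U$. By (U2), the varieties $Y^{m(i)}_i$ are the reductions of a subvariety $Y\subsetneq X$.

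Let $X'$ be the canonical modification of the normalization of $Y$, and let $f:X'\to X$ be the induced morphism. Then $X'$ is klt and $\dim X'<n$.

By (Q6), the pairs in the third item, for $m=m(i)$, pull back crepantly to pairs $(X'_i,\Gamma'_i)$ with $\Gamma'_i\ge0$. The divisors $\Gamma'_i$ converge to $f^*D'-K_{X'}$. Lemma 4.2(a) gives pairs $(X',\Psi^k)$ with
$$K_{X'}+\Psi^k\to f^*D'$$
such that, for each $k$ and almost all $i$,
$$f\big(\operatorname{Nklt}(X',\Psi^k)_i\big)\subset\Sigma_i^{m(i)}.\tag{5.3}$$

**Step 5: induction.**

By (R2), there are extremal rays $R'_i$ of $\overline{NE}(X'_i)$ with $f_*R'_i=R_i$. They are $f^*D'_i$-negative by (5.2). By (5.3) and (R2), every $\operatorname{Nklt}(X',\Psi^k)$ is thin with respect to the $R'_i$.

By induction, for almost all $i$, the ray $R'_i$ is spanned by a rational curve $C'$ with $-f^*D'_i\cdot C'\le2n$. Its image $C$ is a rational curve spanning $R_i$. By (5.2),
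$$-D_i\cdot C\le-D'_i\cdot C\le-f^*D'_i\cdot C'\le2n.$$
So $R_i$ is $D_i$-short, a contradiction. ∎

### Proof of Theorem D

Any Zariski dense set of closed points of $\operatorname{Spec}A$ contains a *generic sequence* $(\mu_i)$, meaning that each nonzero element of $A$ vanishes at only finitely many $\mu_i$. This holds because $A$ is countable. With $k_i=\overline{k(\mu_i)}$, such a sequence gives an embedding $A\subset\mathbb K$. The reductions of $X_{\mathbb K}$ are the $X_{\mu_i}$.

Suppose the theorem fails. Then there is a generic sequence such that each $X_{\mu_i}$ has a $D$-negative extremal ray $R_i$ that is not $D$-short.

The lc pairs approximating $D$ are all defined over a countable algebraically closed field containing $A$. The embedding $A\subset\mathbb K$ extends to this field. So $D$ is limit adjoint on $X_{\mathbb K}$.

Let $f:X'\to X_{\mathbb K}$ be the canonical modification, and let $(X',\Delta^m)$ be the crepant pullbacks of the approximating pairs. By (Q6), $\Delta^m\ge0$. The pairs $(X',(1-1/m)\Delta^m)$ are klt, and their log canonical classes tend to $f^*D$.

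Lift the $R_i$ to $X'_i$ by (R2). Proposition 5.2 shows that almost all the lifted rays are short. Hence so are almost all the $R_i$, a contradiction. ∎

## 6. Applications

### Proof of Theorem C

By Bertini's theorem, adding a nef $\mathbb Q$-Cartier divisor to a limit adjoint class gives a limit adjoint class.

(a) The hypothesis therefore implies that $aN$ is limit adjoint for all large integers $a$. Let $rN$ be Cartier, and fix such an $a>2nr$. Apply Theorem D to $aN$.

Suppose $N_\mu$ is not nef for some $\mu$ in the resulting open set. Then some extremal ray is $N_\mu$-negative, and it is spanned by a curve $C$ with
$$a/r\le-aN_\mu\cdot C\le2n.$$
This contradicts the choice of $a$.

(b) Choose a generic sequence with every $X_{\mu_i}$ globally F-split. Let $f:X'\to X_{\mathbb K}$ be the canonical modification. By (Q7) and (Q6), there are lc pairs $(X'_i,\Gamma_i)$ with $\Gamma_i\equiv-K_{X'_i}$. Lemma 4.2(a) gives klt pairs $(X',B^m)$ with $K_{X'}+B^m\to0$.

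Thus $af^*N$ is limit adjoint for every integer $a>0$. The argument in (a) shows that $f^*N$ is nef on the general fibres of a model of $X'$ over some finitely generated ring $A'\supset A$.

Nefness descends along surjective proper morphisms. By Chevalley's theorem, the image of a dense open subset of $\operatorname{Spec}A'$ contains a dense open subset of $\operatorname{Spec}A$. So $N_\mu$ is nef for general $\mu$. ∎

### Proof of Theorem A

For general $\mu$, the divisor $N_\mu$ is nef by Theorem C(b), and
$$h^j(X,\mathcal O_X(N))=h^j(X_\mu,\mathcal O_{X_\mu}(N_\mu)).$$
Choose such a $\mu$ with $X_\mu$ globally F-regular. Nef $\mathbb Q$-Cartier Weil divisors on a globally F-regular projective variety have no higher cohomology ([Sm]; [CKT, Proposition 3.1]). ∎

### Proof of Theorem B

Put $N=-(K_X+\Delta)$. Choose a general $\mu$ with $(X_\mu,\Delta_\mu)$ globally F-regular. By (Q7), this pair is klt and $N_\mu$ is big. Comparing discrepancies on a log resolution shows that $(X,\Delta)$ is klt.

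By Theorem C, $N_\mu$ is also nef. Hence $N^n=N_\mu^n>0$. Since $N$ is nef, it is big. Kodaira's lemma then shows that $X$ is of Fano type. ∎

### Anticanonical minimal models

Let $X$ be $\mathbb Q$-Gorenstein. By an *anticanonical minimal model* we mean a birational contraction $X\dashrightarrow Y$ to a normal projective $\mathbb Q$-Gorenstein variety such that $-K_Y$ is nef and
$$E:=h^*K_Y-g^*K_X\ge0$$
on a common resolution $g:W\to X$, $h:W\to Y$. This includes the models of [CJL].

**Corollary 6.1.** *If $X$ is of dense globally F-regular type and has an anticanonical minimal model, then $X$ is of Fano type.*

*Proof.* Global F-regularity passes to open subsets and extends across codimension two on normal varieties. So $Y$ is of dense globally F-regular type. By Theorem B, $Y$ is klt and $-K_Y$ is nef and big.

Choose a klt pair $(Y,B_Y)$ with $K_Y+B_Y\sim_{\mathbb Q}0$, and put $B=g_*(h^*B_Y+E)\ge0$. Then $K_X+B\sim_{\mathbb Q}0$, and $(X,B)$ is crepant to $(Y,B_Y)$, hence klt. The divisor $B\sim_{\mathbb Q}-K_X$ is big because $E\ge0$. So $X$ is of Fano type. ∎
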